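\documentclass[12pt,a4paper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[round]{natbib}
\usepackage[hidelinks]{hyperref}

\newcommand{\Rev}{\textnormal{\textsc{Rev}}}
\newcommand{\SRev}{\textnormal{\textsc{SRev}}}
\newcommand{\BRev}{\textnormal{\textsc{BRev}}}
\newcommand{\TRev}{\textnormal{\textsc{TRev}}}
\newcommand{\IRev}{\textnormal{\textsc{IRev}}}
\newcommand{\LRev}{\textnormal{\textsc{LRev}}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\RR}{\mathbb{R}_{+}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\NF}{NF}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\Var}{Var}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{problem}[theorem]{Open Problem}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
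\newlist{parts}{enumerate}{1}
\setlist[parts]{label=\alph*.,ref=\alph*}

\title{How Much Independence Do Simple Auctions Need?}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A seller offers $n$ items to an additive buyer. If the item values are mutually independent, then the better of selling separately and selling one bundle earns a constant fraction of the optimal revenue. If they are arbitrarily correlated, then no positive fraction is guaranteed. We settle the intermediate case of \emph{pairwise} independence, in which two values may completely reveal a third.

We show that the better of the two mechanisms still earns a fifth of the optimal revenue. We also obtain constant factors for any number of additive buyers and for any number of unit-demand buyers. For a subadditive buyer the answer is different: with $k$-wise independent items the worst-case factor is $\Theta(\log(2n/k))$, so it is constant only if $k=\Omega(n)$.
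\end{abstract}

\section{Introduction}

Much of the case for simple selling mechanisms rests on approximation theorems, and most of these theorems assume that a large collection of values is mutually independent. This is a demanding assumption. A seller can compare items two at a time, but mutual independence constrains exponentially many joint events. It is therefore important to know how much of the assumption the theorems really use.

We study this question first in the basic multi-item scenario. A seller has $n$ items. A single buyer has a private value $v_j$ for each item $j$, and values a set of items at the sum of their values. The seller knows the distribution of $(v_1,\ldots,v_n)$ and wishes to maximize her expected revenue. For one item a posted price is optimal \citep{M81}. For several mutually independent items, following \citet{HN12} and \citet{LY13}, \citet{BILW} proved that either separate prices or a single price for the grand bundle comes within a factor of $6$ of the optimum. The factor was improved to $5.2$ by \citet{MS21}, and \citet{H26} recently placed it between $2.11$ and $2.645$. Under arbitrary correlation it is infinite, already for two items \citep{BCKW,HN13}.

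\citet{BILW} asked whether their theorem extends to limited forms of correlation. Extensions are known when values are certain linear combinations of independent features \citep{BDHS}, and when they form a Markov random field of bounded weighted degree \citep{CO21,LPS24}. Neither model covers pairwise independence, the standard weakening of independence in computer science. To see what this weakening allows, take independent $U_1,U_2$ uniform on $(0,1)$, and let
\begin{equation}\label{eq:example}
v_1=1/U_1,\qquad v_2=U_2,\qquad v_3=(U_1+U_2)\bmod 1 .
\end{equation}
Every two of these values are independent. Yet $v_1$, whose mean is infinite, can be read off from the two cheap items. Can a seller who knows such hidden relations use them to earn far more than the simple mechanisms do? To our knowledge, no constant bound on her advantage was known.

Our main result is that she cannot.

\begin{definition}[$\Rev$; $\SRev$; $\BRev$]
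For a single buyer whose valuation has distribution $F$, let $\Rev(F)$ be the supremum revenue of incentive-compatible, individually rational mechanisms, which may be randomized. Let $\SRev(F)$ be the supremum revenue from posting a price for each item, and $\BRev(F)$ the supremum revenue from posting a price for the grand bundle.
\end{definition}

\begin{theorem}\label{thm:single}
For an additive buyer whose item values are pairwise independent,
\[\Rev(F)\le 5\cdot\max\{\SRev(F),\BRev(F)\}.\]
\end{theorem}

Here and below, the marginal distributions are arbitrary and may be unbounded. The proof starts from an idea of \citet{BGN}, who used it to bound menu sizes. They observed that independence is needed only to dispose of buyer types with two or more high values. Once a single value is high, a price discount makes any menu behave like $n$ single-item mechanisms, whatever the correlation. Having two high values is an event about \emph{pairs}, and this is what we exploit.

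With several buyers, the role of the bundle price is played by an entry fee \citep{Y15,CM16,CZ17}.

\begin{definition}[$\TRev$; $\IRev$; $\LRev$]
In a \emph{sequential tariff}, each buyer is assigned a fixed entry fee and fixed item prices. The buyers arrive in a fixed order. Each sees the unsold items, and either leaves or pays her fee and buys any of them at her prices. If all fees are zero, the mechanism is a \emph{sequential item pricing}.

A \emph{lookahead auction} \citep[after][]{R01} sells each item to its highest bidder (breaking ties by index) if her bid exceeds a reserve, which may depend on all bids of the other buyers. She pays the larger of the reserve and the second-highest bid.

We write $\TRev$, $\IRev$ and $\LRev$ for the supremum revenues of these three classes, respectively.
\end{definition}

\begin{theorem}\label{thm:additive}
Consider $m$ additive buyers whose $mn$ item values are pairwise independent.
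\begin{parts}
\item If the buyers are mutually independent, then every Bayesian incentive-compatible, interim individually rational mechanism earns at most $20\cdot\TRev$.
\item With no further assumption, every dominant-strategy incentive-compatible, ex-post individually rational mechanism earns at most $20\cdot\max\{\TRev,\LRev\}$.
\end{parts}
\end{theorem}

Lookahead auctions cannot be dropped from Part~b. If the values in \eqref{eq:example} belong to three buyers of one item, then $\LRev=\infty$ while $\TRev\le2$. In Part~a, a (randomized) tariff with the stated guarantee can be chosen from the marginal distributions alone. This has the following consequence.

\begin{corollary}\label{cor:marginals}
In the setting of Theorem~\ref{thm:additive}(a), the optimal revenue is within a factor of $20$, in both directions, of the optimal revenue from the product of the marginals.
\end{corollary}

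A \emph{unit-demand} buyer values a set at its best item. For such buyers, item prices are known to be approximately optimal under mutual independence \citep{CHMS,CMS}. This too survives.

\begin{theorem}\label{thm:unit}
Consider $m$ mutually independent unit-demand buyers, each with pairwise independent item values. Every Bayesian incentive-compatible, interim individually rational mechanism earns at most $14\cdot\IRev$.
\end{theorem}

\citet{RW15} extended the single-buyer theorem to all subadditive valuations over mutually independent items, so one might expect pairwise independence to suffice there as well. It does not, and we determine how much independence is needed.

\begin{definition}[Simplicity Gap]
A random valuation $v$ is \emph{subadditive over $k$-wise independent items} if each item $j$ has a random attribute $\theta_j$, every $k$ of the attributes are mutually independent, $v(S)$ is a function of $(\theta_j)_{j\in S}$ for each set $S$, and $v$ is always monotone and subadditive. Let $G(n,k)$ be the supremum of $\Rev/\max\{\SRev,\BRev\}$ over all such valuations on $n$ items for which the denominator is positive and finite.
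\end{definition}

\begin{theorem}\label{thm:subadditive}
$G(n,k)=\Theta\bigl(\log(2n/k)\bigr)$, uniformly over $2\le k\le n$. The lower bound holds for submodular valuations. For $k=2$, it holds even for a buyer who is additive subject to a fixed matroid constraint.
\end{theorem}

Two questions remain that we would particularly like to see answered.

\begin{problem}
Is the best constant in Theorem~\ref{thm:single} strictly larger than the best constant for mutually independent values?
\end{problem}

\begin{problem}
Which matroid constraints admit a constant factor under pairwise independence?
\end{problem}

\subsection{Further Related Literature}

Limited independence has been studied for posted prices and prophet inequalities \citep{CGLW}, for selection under matroid constraints \citep{DKP}, and for single-item auctions \citep{GW24}. These works ask how well given mechanisms or selection rules perform when independence is weakened. Our difficulty is on the other side of the comparison, since we must bound the revenue of every multi-item mechanism.

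The closest technical work is that of \citet{LPS24}. Adapting a lemma of \citet{RW15}, they halve all prices to show that, under any correlation, the revenue from two groups of items is at most twice the sum of the welfare of one group and the revenue from the other. Their approximation factors grow linearly with the weighted degree of the Markov random field, which is unbounded on pairwise independent distributions. Our Lemma~\ref{lem:one} is a relative of their lemma in which the item that is singled out depends on the type. Its logarithm comes from comparing utilities at two scales of prices, a device of \citet{CTT19}.

Separating the favorite item from the rest is due to \citet{CMS} and \citet{CDW16}, and bounding the truncated values through their variance is due to \citet{BILW}. Other borrowed ideas are credited where they appear. Apart from textbook facts, the proofs are self-contained.

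\section{Upper Bound for a Single Additive Buyer}\label{sec:single}

This section proves Theorem~\ref{thm:single}. Section~\ref{sec:overview} outlines the argument, Sections~\ref{sec:one}--\ref{sec:core} carry out its three steps, and Section~\ref{sec:combine} combines them. The first two steps are stated in the generality needed for the later sections.

\subsection{Proof Overview}\label{sec:overview}

\paragraph{Why Conditioning Fails} The usual proofs fix the values of all items but one and apply single-item theory to the remaining item. Under pairwise independence the remaining value may then be a constant, and in \eqref{eq:example} the resulting bound is infinite. The same obstacle affects the way in which \citet{BGN} discard types with two high values, since they bound the \emph{revenue} from these types by an inequality of \citet{HN12} for product distributions. We never condition on other items, and we bound only the \emph{value} of the second and later high items.

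\paragraph{Step 1: Charge the highest value to single-item prices} A buyer can always choose a menu entry for the sake of her favorite item alone. This limits what the seller can charge for that item, whatever the other items reveal. As in \citet{BGN}, we strip the entries down to one item and discount their prices. The revenue is then bounded in terms of $\SRev$ and the total value of the other items.

\paragraph{Step 2: Show that the other high values are worth little} The expected number of values above $t$ is at most $\SRev/t$, which is not integrable at infinity. The expected number of \emph{pairs} above $t$ is at most the square of this, which is.

\paragraph{Step 3: Charge the low values to the bundle} The sum of the truncated values has small variance. Its mean therefore cannot be large unless some bundle price earns a lot.

\subsection{Preliminaries}

\begin{definition}[Notation]
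Let $[n]=\{1,\ldots,n\}$, $t^+=\max\{t,0\}$ and $s\wedge t=\min\{s,t\}$. The last two operations apply to vectors coordinatewise. For a nonnegative random variable $X$, let $R(X)=\sup_{t>0}t\cdot\PP[X>t]$. For $y\in\RR^n$, the \emph{non-favorite sum} is $\NF(y)=\sum_jy_j-\max_jy_j$.
\end{definition}

A largest coordinate of $y$ is also a largest coordinate of $y\wedge\tau$ and of $(y-\tau)^+$. Hence
\begin{equation}\label{eq:split}
\NF(y)=\NF(y\wedge\tau)+\NF\bigl((y-\tau)^+\bigr)\qquad\text{for every }\tau\ge0.
\end{equation}

\begin{definition}[Type; Mechanism]
A \emph{type} is a monotone function $v:2^{[n]}\to\RR$ with $v(\emptyset)=0$. We write $v_j=v(\{j\})$. A single-buyer \emph{mechanism} measurably assigns to each possible type $v$ an \emph{entry}, consisting of a lottery over bundles and a price $p(v)\ge0$. We write $x_j(v)$ for the probability that this lottery awards item $j$, and $\val(v)$ for its expected value to $v$. The mechanism is \emph{incentive compatible (IC)} and \emph{individually rational (IR)} if each type weakly prefers her entry to every other entry and to the null entry, which gives nothing and costs nothing.
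\end{definition}

A buyer facing a tariff enters only if doing so is strictly profitable. Among utility-maximizing bundles, she takes the lexicographically first one of smallest size. Item prices may be infinite. Thus $\BRev=R(v([n]))$, and for an additive buyer $\SRev=\sum_jR(v_j)$.

\subsection{The Highest Value}\label{sec:one}

The first step uses no independence at all.

\begin{lemma}\label{lem:one}
Fix an IC and IR mechanism, an arbitrary distribution of types, thresholds $a\in\RR^n$, and $\alpha\in(0,1)$. Let $w_j=(v_j-a_j)^+$, and let $j^*$ be the first index that maximizes $w_j$. Then
\[
(1-\alpha)\,\E[p(v)]\le\E\bigl[\val(v)-w_{j^*}x_{j^*}(v)\bigr]+\ln(1/\alpha)\sum_{j}R(w_j).
\]
\end{lemma}

\begin{proof}
For each item $j$ and each $t\ge0$, let
\[U_j(t)=\sup\,\bigl\{(a_j+t)\,x_j-p\bigr\},\]
where the supremum is over all entries, including the null entry. This function is nonnegative, convex, nondecreasing and $1$-Lipschitz. Its right derivative is therefore the distribution function of a measure $\rho_j$ on $\RR$ of mass at most $1$, and
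\[U_j(t)=U_j(0)+\int(t-q)^+\,d\rho_j(q).\]
(This is the familiar description of a single-item mechanism as a random posted price.) Define
\[h_j(t)=\int\bigl[(t-\alpha q)^+-(t-q)^+\bigr]\,d\rho_j(q)\ge0 .\]
Since $U_j(0)\ge0$, we have $\alpha U_j(t/\alpha)-U_j(t)\le h_j(t)$.

We claim that for every type $v$ and every item $j$,
\begin{equation}\label{eq:pointwise}
(1-\alpha)\,p(v)\le\val(v)-w_jx_j(v)+h_j(w_j).
\end{equation}
If $w_j=0$, this follows from IR. Otherwise $v_j=a_j+w_j$. By monotonicity, $v$ values any entry at no less than $v_j$ times its probability of awarding $j$. So IC and IR give
\[p(v)\le\val(v)-U_j(w_j).\]
The entry of $v$ is itself a candidate in the definition of $U_j(w_j/\alpha)$, and $a_j\ge0$, so
\[-\alpha\,p(v)\le\alpha U_j(w_j/\alpha)-w_jx_j(v).\]
Adding the two inequalities proves \eqref{eq:pointwise}.

Apply \eqref{eq:pointwise} with $j=j^*$, bound $h_{j^*}(w_{j^*})$ by $\sum_jh_j(w_j)$, and take expectations. The lemma follows because
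\[
\E[h_j(w_j)]=\int\!\!\int_{\alpha q}^{q}\PP[w_j>t]\,dt\,d\rho_j(q)\le R(w_j)\ln(1/\alpha).\qedhere
\]
\end{proof}

For an additive buyer, $v_j\le a_j+w_j$ gives
\begin{equation}\label{eq:additive}
\val(v)-w_{j^*}x_{j^*}(v)\le\sum_ja_jx_j(v)+\NF(w).
\end{equation}

\subsection{The Other High Values}\label{sec:two}

The next lemma collects the consequences of pairwise independence that we need. Part~b is the bound on what \citet{BGN} call second-order tails.

\begin{lemma}\label{lem:pairs}
Let $X=(X_1,\ldots,X_n)$ be nonnegative and pairwise independent, let $\lambda(t)=\sum_j\PP[X_j>t]$, and let $\tau\ge0$.
\begin{parts}
\item $\PP[\max_jX_j>\tau]\ge\lambda(\tau)/(1+\lambda(\tau))$.
\item $\E\bigl[\NF((X-\tau)^+)\bigr]\le\frac12\int_\tau^\infty\lambda(t)^2\,dt$.
\item $\Var\bigl(\sum_j(X_j\wedge\tau)\bigr)\le\int_0^\tau2t\lambda(t)\,dt$.
\item If $\lambda(\tau)\le\frac12$, then for every $j$ and every bounded measurable $g\ge0$,
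\[\E\bigl[g(X_j)\,\one\{X_l\le\tau\text{ for all }l\ne j\}\bigr]\ge\tfrac12\,\E[g(X_j)].\]
\end{parts}
\end{lemma}

\begin{proof}
Let $K(t)$ be the number of indices with $X_j>t$. Then $\E[K(t)]=\lambda(t)$, and pairwise independence gives $\E[K(t)(K(t)-1)]\le\lambda(t)^2$.

By Cauchy--Schwarz, $\lambda(\tau)^2\le\PP[K(\tau)\ge1]\cdot(\lambda(\tau)+\lambda(\tau)^2)$, which gives Part~a. Part~b follows from $\NF((X-\tau)^+)=\int_\tau^\infty(K(t)-1)^+dt$ and $(K-1)^+\le K(K-1)/2$. In Part~c the variances add up, and each is at most $\E[(X_j\wedge\tau)^2]=\int_0^\tau2t\,\PP[X_j>t]\,dt$. In Part~d the indicator is at least $1-\sum_{l\ne j}\one\{X_l>\tau\}$, and each term of this sum is independent of $X_j$.
\end{proof}

We will often combine this lemma with the bound $\lambda(t)\le\sum_jR(X_j)/t$, which holds by the definition of $R$.

\subsection{The Low Values}\label{sec:core}

\begin{lemma}\label{lem:core}
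For an additive buyer with pairwise independent values, if $\SRev\le1$ and $\BRev\le1$, then $\E[\NF(v\wedge2)]\le2.08$.
\end{lemma}

\begin{proof}
Let $C=\sum_j(v_j\wedge2)$, $\mu=\E[C]$, and $\varphi(t)=\PP[\max_jv_j>t]$. Then
\[\E[\NF(v\wedge2)]=\mu-\int_0^2\varphi(t)\,dt.\]
Lemma~\ref{lem:pairs}(a) and $t\lambda(t)\le1$ give $t\lambda(t)\le t(1+\lambda(t))\varphi(t)\le(t+1)\varphi(t)$. Since $\varphi$ is nonincreasing, $\int_0^2(t-1)\varphi(t)\,dt\le0$. So by Lemma~\ref{lem:pairs}(c),
\[\Var(C)\le\int_0^22(t+1)\varphi(t)\,dt\le4\int_0^2\varphi(t)\,dt.\]
It therefore suffices to bound $\mu-\Var(C)/4=\E[\psi(C)]$, where $\psi(t)=t-(t-\mu)^2/4$.

Put $h=\mu+2\ge2$, so that $\psi'(t)=(h-t)/2$. As $\BRev\le1$, we have $\PP[C>t]\le\min\{1,1/t\}$. Discarding the range $t>h$, where $\psi'$ is negative, we obtain
\begin{align*}
\E[\psi(C)]&=\psi(0)+\int_0^\infty\psi'(t)\,\PP[C>t]\,dt\le\psi(1)+\int_1^h\frac{h-t}{2t}\,dt\\
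&=1-\frac{(h-3)^2}{4}+\frac{h\ln h-h+1}{2}=:f(h).
\end{align*}
Here $f'(h)=(3-h+\ln h)/2$, and $f''\le-1/4$ on $[2,\infty)$. Taylor's theorem at $4.5$ gives $f(h)\le f(4.5)+2f'(4.5)^2$. Since $f(4.5)<2.072$ and $|f'(4.5)|<0.003$, the lemma follows.
\end{proof}

\subsection{Combining the Steps}\label{sec:combine}

\begin{proof}[Proof of Theorem~\ref{thm:single}]
The claim is trivial if $\max\{\SRev,\BRev\}$ is zero or infinite, so we rescale it to be $1$. By \eqref{eq:split}, Lemma~\ref{lem:core} and Lemma~\ref{lem:pairs}(b),
\[\E[\NF(v)]\le2.08+\frac12\int_2^\infty\frac{dt}{t^2}=2.33 .\]
Apply Lemma~\ref{lem:one} and \eqref{eq:additive} with $a=0$ and $\alpha=1/5$. Every IC and IR mechanism earns at most $\frac54(2.33+\ln5)<5$.
\end{proof}

\section{Tariffs for Many Additive Buyers}

We now prove Theorem~\ref{thm:additive} and Corollary~\ref{cor:marginals}. We give each item a threshold that is exceeded by at most half a buyer in expectation. The value below the threshold is paid for at most once, because the item is sold at most once. Above the threshold there is little competition, so the buyers can be treated one at a time.

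Let $v_{ij}$ be the value of buyer $i$ for item $j$, and define
\begin{gather*}
c_j=\min\Bigl\{t\ge0:\sum_i\PP[v_{ij}>t]\le\tfrac12\Bigr\},\qquad w_{ij}=(v_{ij}-c_j)^+,\\
r_i=\sum_jR(w_{ij}),\qquad C_i=\sum_j(w_{ij}\wedge r_i),\qquad\mu_i=\E[C_i].
\end{gather*}
The minimum exists by right-continuity. Let $r=\sum_ir_i$ and $\mu=\sum_i\mu_i$, and set
\[T=\max\Bigl\{\frac13\sum_jc_j,\ \ \frac r2,\ \ \frac{0.4\mu-r/\sqrt2}{\ln10}\Bigr\},\]
with $T=\infty$ if $r=\infty$. All of the numbers just defined depend only on the marginals.

\begin{lemma}\label{lem:tariffs}
If the $mn$ values are pairwise independent, then $\TRev\ge T$.
\end{lemma}

\begin{proof}
We give a tariff for each of the three terms.

First, charge no fees, and offer each item with $c_j>0$ to everyone at a price just below $c_j$. The expected number of buyers whose value exceeds this price is more than $1/2$. By Lemma~\ref{lem:pairs}(a), the item sells with probability at least $1/3$.

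For the other two terms, let $A_{ij}$ be the event that $w_{lj}=0$ for all buyers $l\ne i$. If all prices of item $j$ are at least $c_j$, then on $A_{ij}$ the item is available to buyer $i$. By Lemma~\ref{lem:pairs}(d),
\begin{equation}\label{eq:available}
\E[g(w_{ij})\one_{A_{ij}}]\ge\tfrac12\,\E[g(w_{ij})]\qquad\text{for bounded }g\ge0.
\end{equation}

Second, charge no fees and use prices $c_j+t_{ij}$ with $t_{ij}>0$. By \eqref{eq:available}, the revenue is at least $\frac12\sum_{i,j}t_{ij}\PP[w_{ij}>t_{ij}]$. The supremum of this expression is $r/2$. In particular, we may now assume $r<\infty$.

Third, use the prices $c_j$ together with entry fees. Before her fee, buyer $i$ can obtain a surplus of at least $Z_i=\sum_j(w_{ij}\wedge r_i)\one_{A_{ij}}$. We have $Z_i\le C_i$, and $\E[Z_i]\ge\mu_i/2$ by \eqref{eq:available}. Lemma~\ref{lem:pairs}(c) gives $\Var(C_i)\le2r_i^2$, so $\E[(C_i-\mu_i)^+]=\frac12\E|C_i-\mu_i|\le r_i/\sqrt2$. Hence
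\[\E[Z_i\wedge\mu_i]\ge\mu_i/2-r_i/\sqrt2 .\]
Draw her fee independently, with density $1/(f\ln10)$ on $[\mu_i/10,\mu_i]$. She pays a fee $f$ whenever $Z_i>f$, so her expected payment is at least
\[
\frac1{\ln10}\int_{\mu_i/10}^{\mu_i}\PP[Z_i>f]\,df\ge\frac{0.4\mu_i-r_i/\sqrt2}{\ln10}.
\]
(If $\mu_i=0$, a zero fee meets this bound.) Sum over $i$. Some realization of the fees earns at least the average.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:additive}]
We may assume $T<\infty$. By the definition of $T$,
\[\sum_jc_j\le3T,\qquad r\le2T,\qquad\mu\le2.5\,(\ln10+\sqrt2)\,T\le9.3\,T.\]
Write $w_i=(w_{i1},\ldots,w_{in})$. By \eqref{eq:split} and Lemma~\ref{lem:pairs}(b) with $\tau=r_i$, we have $\E[\NF(w_i)]\le\mu_i+r_i/2$. Therefore
\begin{equation}\label{eq:welfare}
\sum_jc_j+\sum_i\E[\NF(w_i)]\le13.3\,T .
\end{equation}

For Part~a, average the given mechanism over the types of all buyers other than $i$. Since the buyers are independent, the result is an IC and IR mechanism for buyer $i$. Apply Lemma~\ref{lem:one} and \eqref{eq:additive} to it with $a=c$ and $\alpha=1/10$, and sum over $i$. Each item is allocated with total probability at most $1$, so the threshold terms add up to at most $\sum_jc_j$. By \eqref{eq:welfare}, the revenue $\Pi$ satisfies
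\[0.9\,\Pi\le13.3\,T+r\ln10\le17.91\,T .\]
Thus $\Pi\le19.9\,T$, and Lemma~\ref{lem:tariffs} completes Part~a.

For Part~b, fix the types $v_{-i}$ of the other buyers. Buyer $i$ again faces an IC and IR mechanism. Since Lemma~\ref{lem:one} holds for every distribution, we may apply it to her conditional distribution. Taking expectations and summing over $i$ gives
\[0.9\,\Pi\le13.3\,T+r^*\ln10,\qquad\text{where }r^*=\sum_{i,j}\E\bigl[R(w_{ij}\mid v_{-i})\bigr],\]
and $R(\cdot\mid v_{-i})$ refers to the conditional distribution. It remains to show that $r^*\le\LRev+T$.

The supremum defining $R$ may be taken over the positive rationals. Choosing the best of finitely many rationals and using monotone convergence, we see that $r^*$ is the supremum of $\sum_{i,j}\E[t_{ij}\one\{w_{ij}>t_{ij}\}]$ over bounded measurable functions $t_{ij}=t_{ij}(v_{-i})>0$. Fix such functions, and run the lookahead auction with reserves $c_j+t_{ij}$. For each item $j$, the highest bidder pays at least her term $t_{ij}\one\{w_{ij}>t_{ij}\}$. The terms of the other buyers add up to at most $\NF(w_{1j},\ldots,w_{mj})$. Let $s_j=\sum_iR(w_{ij})$. Applying Lemma~\ref{lem:pairs}(b) across buyers,
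\[
\E[\NF(w_{1j},\ldots,w_{mj})]\le\frac12\int_0^\infty\min\{1/2,\,s_j/t\}^2\,dt=\frac{s_j}2 .
\]
Since $\sum_js_j=r$, we conclude that $r^*\le\LRev+r/2\le\LRev+T$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:marginals}]
The two distributions have the same $T$. For each of them, the optimal revenue lies between $T$ and $20\,T$.
\end{proof}

\section{Item Pricing for Many Unit-Demand Buyers}

This section proves Theorem~\ref{thm:unit}. We bound the revenue from each buyer by the profit of an item pricing when items have production costs. We then choose the costs to be the multipliers of the ex-ante supply constraints. The ex-ante relaxation is due to \citet{A14}, and its use with production costs and item pricings to \citet{CRTT}. The new part is the single-buyer bound, Lemma~\ref{lem:profit}.

For a unit-demand buyer, $\sum_jR(v_j)$ can be much larger than the optimal revenue. So we first raise the thresholds until they are rarely exceeded.

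\begin{lemma}\label{lem:rare}
Let $X$ and $\lambda$ be as in Lemma~\ref{lem:pairs}, let $0<P<\infty$ satisfy $R(\max_jX_j)\le P$, and let $w=(X-3P)^+$. Then $\lambda(3P)\le1/2$, $\E[\NF(w)]\le P/4$, and
\[
\sum_jR(w_j)\le2\sup_{t_1,\ldots,t_n>0}\ \sum_jt_j\,\PP[w_j>t_j\text{ and }w_l=0\text{ for all }l\ne j].
\]
\end{lemma}

\begin{proof}
Lemma~\ref{lem:pairs}(a) gives $\lambda(t)/(1+\lambda(t))\le P/t$, so $\lambda(t)\le P/(t-P)$ for $t>P$. This proves the first claim. The other two follow from Parts~b and~d of that lemma with $\tau=3P$.
\end{proof}

\begin{lemma}\label{lem:profit}
Consider a unit-demand buyer with pairwise independent values. For $c\in\RR^n$, let $P(c)$ be the supremum expected profit of an item pricing when selling item $j$ costs the seller $c_j$. Every IC and IR mechanism satisfies
\[\E[p(v)]\le\tfrac43\sum_jc_j\,\E[x_j(v)]+7P(c).\]
\end{lemma}

\begin{proof}
Let $P=P(c)$ and $X_j=(v_j-c_j)^+$. The prices $c_j+t$ make a profit of $t\,\PP[\max_jX_j>t]$, so $R(\max_jX_j)\le P$. If $P=0$, then $X=0$ almost surely and the claim follows from IR. So assume $0<P<\infty$, and let $w=(X-3P)^+$.

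At the prices $c_j+3P+t_j$, the buyer takes item $j$ whenever $w_j>t_j$ and all other $w_l$ vanish. Lemma~\ref{lem:rare} thus gives $\sum_jR(w_j)\le2P$.

Every nonempty bundle $S$ has an item $l\in S$ with $v(S)=v_l\le c_l+(X_l\wedge3P)+w_l$. Either $l=j^*$ or $w_l\le\NF(w)$. Hence, for every $S$,
\[
v(S)-w_{j^*}\one\{j^*\in S\}\le\sum_{j\in S}c_j+\bigl(\max_jX_j\bigr)\wedge3P+\NF(w).
\]
The last two terms have expectations at most $(1+\ln3)P$ and $P/4$. Lemma~\ref{lem:one} with $a_j=c_j+3P$ and $\alpha=1/4$ now yields
\[\tfrac34\,\E[p(v)]\le\sum_jc_j\,\E[x_j(v)]+\bigl(\tfrac54+\ln3+2\ln4\bigr)P .\]
The coefficient of $P$ is less than $21/4$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:unit}]
Let $P_i(c)$ be the profit in Lemma~\ref{lem:profit} for buyer $i$. Apply that lemma to each buyer, averaging the given mechanism over the others. Its revenue $\Pi$ satisfies
\begin{equation}\label{eq:dual}
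\Pi\le7\Bigl(\sum_jc_j+\sum_iP_i(c)\Bigr)\qquad\text{for every }c\in\RR^n.
\end{equation}

Suppose for the moment that supply is unlimited, and that each buyer $i$ is offered a price vector $\pi_i$ drawn independently from a finitely supported distribution. Let $z$ be the expected revenue, and $q_j$ the expected number of copies of item $j$ sold. The achievable pairs $(z,q)$ form a convex set containing the origin. Let $z^*$ be the supremum of $z$ subject to $q_j\le1$ for all $j$.

The origin satisfies these constraints strictly. So if $z^*<\infty$, Lagrangian duality provides $c\in\RR^n$ such that $z+\sum_jc_j(1-q_j)\le z^*$ for all achievable $(z,q)$. This says that $\sum_jc_j+\sum_iP_i(c)\le z^*$. By \eqref{eq:dual}, $\Pi\le7z^*$, which also holds if $z^*=\infty$.

It remains to show that $\IRev\ge z^*/2$. We use the threshold argument for prophet inequalities \citep{KW12}. Fix random prices as above with all $q_j\le1$. Let $B_{ij}$ be the event that buyer $i$ picks item $j$ under unlimited supply, and let $z_j$ be the expected total payment for item $j$. Now sell sequentially with the true supply, and withhold item $j$ from buyer $i$ if $\pi_{ij}<z_j/2$. Let $\sigma_j$ be the probability that item $j$ is sold.

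If $B_{ij}$ occurs and item $j$ is neither sold nor withheld when buyer $i$ arrives, then she buys it. The event that it is unsold at that time is independent of her type and of $\pi_i$, and has probability at least $1-\sigma_j$. Split each payment for item $j$ into $z_j/2$ and a nonnegative remainder. The expected revenue from this item is at least
\[
\sigma_j\frac{z_j}2+(1-\sigma_j)\sum_i\E\Bigl[\Bigl(\pi_{ij}-\frac{z_j}2\Bigr)^+\one_{B_{ij}}\Bigr]
\ge\sigma_j\frac{z_j}2+(1-\sigma_j)\Bigl(z_j-q_j\frac{z_j}2\Bigr)\ge\frac{z_j}2 .
\]
Summing over $j$, some realization of the prices earns at least $z/2$.
\end{proof}

\section{Tight Bounds for a Subadditive Buyer}

Finally, we prove Theorem~\ref{thm:subadditive}. Steps~1 and~2 of Section~\ref{sec:single} remain valid for a subadditive buyer. Step~3 does not: the value of the low items can spread over $\Theta(\log(2n/k))$ different scales.

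\subsection{Upper Bound}

\begin{lemma}\label{lem:subupper}
For a valuation that is subadditive over $k$-wise independent items, with $2\le k\le n$,
\[\Rev\le\bigl(21+4\ln\lceil n/k\rceil\bigr)\cdot\max\{\SRev,\BRev\}.\]
\end{lemma}

\begin{proof}
As before, rescale so that $\max\{\SRev,\BRev\}=1$. The values $v_j$ are pairwise independent and $R(\max_jv_j)\le\BRev\le1$. So Lemma~\ref{lem:rare} applies with $P=1$ and $w_j=(v_j-3)^+$. Consider the item prices $3+t_j$. If $w_j>t_j$ and all other $w_l$ vanish, then by subadditivity $\{j\}$ is the unique best bundle. Hence $\sum_jR(w_j)\le2$.

Let $Q=\{j:v_j\le3\}$ and $Y=v(Q)$. By monotonicity and subadditivity, every bundle $S$ satisfies
\[v(S)-w_{j^*}\one\{j^*\in S\}\le Y+3\,\bigl|[n]\setminus Q\bigr|+\NF(w).\]
Lemma~\ref{lem:one} with $\alpha=1/2$, together with Lemma~\ref{lem:rare}, gives
\begin{equation}\label{eq:subrev}
\tfrac12\Rev\le\E[Y]+\tfrac32+\tfrac14+2\ln2 .
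\end{equation}

Split the items into $g=\lceil n/k\rceil$ groups of size at most $k$. Within a group, the attributes are mutually independent. Fix a group, call it $\{1,\ldots,d\}$, and let $Y'=v(Q\cap\{1,\ldots,d\})$. We bound the tail of $Y'$ by a stopping argument in the style of Hoffmann-J{\o}rgensen's inequality.

Let $\sigma$ be the first $i$ with $v(Q\cap\{1,\ldots,i\})>2$, if there is one. At that index the value is at most $5$. So for $b\ge0$, the event $Y'>5+b$ implies that $\sigma$ exists and $v(Q\cap\{\sigma+1,\ldots,d\})>b$. The event $\{\sigma=i\}$ is independent of $v(Q\cap\{i+1,\ldots,d\})$, which is at most $Y'$. Summing over $i$ and using $\BRev\le1$,
\[\PP[Y'>5+b]\le\PP[Y'>2]\cdot\PP[Y'>b]\le\tfrac12\,\PP[Y'>b].\]
Thus $\PP[Y'>5i]\le2^{-i}$ for all integers $i\ge0$, and $\E[Y'^2]\le\sum_{i\ge0}25(2i+1)2^{-i}=150$.

By subadditivity, $Y$ is at most the sum of $g$ such variables, so $\E[Y^2]\le150g^2=:H$. Also $\PP[Y>t]\le1/t$, because $Y\le v([n])$. Therefore
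\[\E[Y]\le\E[Y\wedge H]+\E[Y^2]/H\le2+\ln H .\]
Substituting into \eqref{eq:subrev} gives $\Rev\le21+4\ln g$.
\end{proof}

\subsection{Lower Bound}

We build blocks of items that are usually almost worthless and occasionally very valuable, in such a way that no $k$ items reveal which is the case. Within a block, equal-revenue weights defeat item prices. Across blocks, geometrically growing scales defeat the grand bundle. These two devices come from \citet{HN12}, and \citet{BILW} obtain a logarithmic gap under arbitrary correlation. To hide the state of a block we use sets of vectors that have low rank but look independent, as \citet{DKP} do for matroid selection problems.

\begin{definition}[Gadget]
Let $s\ge32$ and $N\ge s^2$ be integers. An \emph{$(N,s,k)$-gadget} is a finite set of items together with two distributions, \emph{on} and \emph{off}, over labelings of the items by vectors of a finite vector space, such that:
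\begin{parts}
\item Both distributions are $k$-wise independent, and they have the same marginals.
\item In the on state, at most $N$ labels are nonzero, and with probability at least $1/2$ the labels have rank at least $N/2$.
\item In the off state, the labels have rank at most $N/s^2$.
\end{parts}
\end{definition}

\begin{lemma}\label{lem:gadget}
On $L=\lfloor\log_2s\rfloor$ copies of an $(N,s,k)$-gadget, there is a submodular valuation over $k$-wise independent items with $\Rev=\Omega(\log^2s)$ and $\max\{\SRev,\BRev\}=O(\log s)$.
\end{lemma}

\begin{proof}
We call the copies blocks, describe the valuation, and then estimate the three revenues.

\paragraph{Construction} The blocks are independent. Block $\ell\in[L]$ is on with probability $2^{-\ell}$, and off otherwise. Each item also has an independent weight $\omega\in[1,s]$ with $\PP[\omega\ge t]=1/t$ for $1\le t\le s$. The weight has mean $\mu=1+\ln s$ and second moment less than $2s$. The attribute of an item consists of its label and its weight. Any $k$ labels in a block have the same product distribution in both states, so the attributes are $k$-wise independent.

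For a bundle $S$, consider its items in block $\ell$, and let $W_\ell(S)$ be $1/N$ times the largest total weight of a subset of them with linearly independent labels. Set $v(S)=\sum_\ell2^\ell W_\ell(S)$. This is a weighted matroid rank function, so it is monotone and submodular. It depends only on the attributes of the items in $S$. Write $W_\ell$ for the value of $W_\ell(\cdot)$ on the grand bundle. An off block has $W_\ell\le1/s$, so all off blocks together are worth at most $\sum_\ell2^\ell/s\le2$.

\paragraph{Optimal Revenue} Offer each block $\ell$ as a separate bundle at price $2^\ell\mu/4$. With probability at least $2^{-\ell}/2$, the block is on and its labels have rank $d\ge N/2$. In that case, choose a basis by looking at the labels only. By Chebyshev's inequality, its weight is at most $d\mu/2$ with probability at most $8s/(d\mu^2)\le16/s\le1/2$. So $W_\ell>\mu/4$ with probability at least $2^{-\ell}/4$. Since $v$ is additive across blocks, $\Rev\ge L\mu/16$.

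\paragraph{Item Prices} Within each block the buyer pays at most her value, so the off blocks yield at most $2$. By subadditivity, she never buys an item $j$ priced above $v_j$. Condition on block $\ell$ being on, and on its labels. An item with a nonzero label then yields at most $2^\ell/N$ in expectation, and the other items yield nothing. So the on state of each block contributes at most $2^{-\ell}\cdot N\cdot2^\ell/N=1$. Hence $\SRev\le L+2$.

\paragraph{The Grand Bundle} Let $I_\ell$ indicate that block $\ell$ is on. The grand bundle is worth at most $\mu X+Z$, where
\[X=\sum_\ell2^\ell I_\ell,\qquad Z=2+\sum_\ell2^\ell I_\ell\,(W_\ell-\mu)^+ .\]
If $X>t$, then some block with $2^{\ell+1}>t$ is on. So $\PP[X>t]\le4/t$. Given that block $\ell$ is on, and given its labels, $NW_\ell$ is bounded by a sum of at most $N$ independent weights. The conditional mean of $(W_\ell-\mu)^+$ is therefore at most $\sqrt{2s/N}\le1$, and $\E[Z]\le L+2$. A bundle price $t$ thus earns at most
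\[t\,\PP[\mu X>t/2]+t\,\PP[Z>t/2]\le8\mu+2(L+2).\]
As $L$ and $\mu$ are both $\Theta(\log s)$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:subadditive}]
The upper bound is Lemma~\ref{lem:subupper}. For the lower bounds we construct two gadgets. In both cases we add worthless items to reach exactly $n$.

\paragraph{Arbitrary $k$} Let $s=\lfloor(n/k)^{1/3}\rfloor$. If $s<32$, the trivial bound $G(n,k)\ge1$ suffices. Otherwise take $N=ks^2$ items, and distinct elements $\xi_1,\ldots,\xi_N$ of a finite field $\FF$.

In the on state, the labels are independent and uniform in $\FF^N$. They have full rank with probability at least $1-\sum_{i\ge1}|\FF|^{-i}\ge1/2$. In the off state, we use the polynomial construction of \citet{J74}. Draw $b_0,\ldots,b_{k-1}$ independently and uniformly from $\FF^N$, and label item $j$ by $\sum_{i<k}\xi_j^{\,i}\,b_i$. Vandermonde matrices are invertible, so any $k$ labels are independent and uniform. The rank is at most $k=N/s^2$.

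This is an $(N,s,k)$-gadget. Lemma~\ref{lem:gadget} uses $LN\le ks^3\le n$ items and gives a gap of $\Omega(\log s)=\Omega(\log(2n/k))$.

\paragraph{A Fixed Matroid} Let $k=2$. We may assume that $n$ is large. Choose a prime $q\in[n^{1/3}/2,\,n^{1/3}]$, and set $N=q$, $s=\lfloor q^{1/4}/2\rfloor$ and $D=\lceil\sqrt{2q}\,\rceil$. The items are the points of the plane $\FF_q^2$. For a point $z$, let $\phi(z)$ list the values at $z$ of all monomials of total degree at most $D$. An \emph{active} point has label $\phi(z)$, and an inactive point has label $0$.

In both states, with probability $1/(q+1)$ no point is active. Otherwise, the active set is a uniformly random set of $q$ points in the on state, and a uniformly random line in the off state. Either kind of random set contains a given point with probability $1/q$, and a given pair with probability $1/(q(q+1))$. So in both states a point is active with probability $1/(q+1)$, and a pair with probability $1/(q+1)^2$. This proves Part~a of the definition.

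Along a line, each monomial is a polynomial of degree at most $D$ in one parameter. The rank in the off state is therefore at most $D+1\le N/s^2$, which is Part~c.

For Part~b, reveal the $q$ random points one at a time. There are more than $q$ monomials, so some nonzero polynomial of degree at most $D$ vanishes on all points revealed so far. It has at most $Dq$ zeros, and any point at which it does not vanish increases the rank. Each step thus fails to increase the rank with probability at most $Dq/(q^2-q)$. By Markov's inequality, the final rank is below $q/2$ with probability at most $2D/(q-1)$. For large $q$, this and the probability $1/(q+1)$ of an empty active set add up to less than $1/2$.

Lemma~\ref{lem:gadget} now uses $Lq^2\le n$ items and gives a gap of $\Omega(\log n)$. In the resulting valuation, inactive items have value zero. Hence $v(S)$ is the maximum of $\sum_{j\in I}v_j$ over the sets $I\subseteq S$ that are independent in one fixed matroid, the direct sum of $L$ copies of the matroid represented by $\phi$.
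\end{proof}

\begin{thebibliography}{99}\small

\bibitem[Alaei(2014)]{A14}
S.~Alaei. Bayesian combinatorial auctions: Expanding single buyer mechanisms to many buyers. \emph{SIAM Journal on Computing}, 43(2), 2014.

\bibitem[Babaioff et~al.(2014)]{BILW}
M.~Babaioff, N.~Immorlica, B.~Lucier, and S.~M. Weinberg. A simple and approximately optimal mechanism for an additive buyer. In \emph{FOCS}, 2014. arXiv:1405.6146.

\bibitem[Babaioff et~al.(2017)]{BGN}
M.~Babaioff, Y.~A. Gonczarowski, and N.~Nisan. The menu-size complexity of revenue approximation. In \emph{STOC}, 2017.

\bibitem[Bateni et~al.(2015)]{BDHS}
M.~Bateni, S.~Dehghani, M.~Hajiaghayi, and S.~Seddighin. Revenue maximization for selling multiple correlated items. In \emph{ESA}, 2015.

\bibitem[Briest et~al.(2010)]{BCKW}
P.~Briest, S.~Chawla, R.~Kleinberg, and S.~M. Weinberg. Pricing randomized allocations. In \emph{SODA}, 2010.

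\bibitem[Cai et~al.(2016)]{CDW16}
Y.~Cai, N.~R. Devanur, and S.~M. Weinberg. A duality based unified approach to Bayesian mechanism design. In \emph{STOC}, 2016.

\bibitem[Cai and Oikonomou(2021)]{CO21}
Y.~Cai and A.~Oikonomou. On simple mechanisms for dependent items. In \emph{EC}, 2021.

\bibitem[Cai and Zhao(2017)]{CZ17}
Y.~Cai and M.~Zhao. Simple mechanisms for subadditive buyers via duality. In \emph{STOC}, 2017.

\bibitem[Caragiannis et~al.(2021)]{CGLW}
I.~Caragiannis, N.~Gravin, P.~Lu, and Z.~Wang. Relaxing the independence assumption in sequential posted pricing, prophet inequality, and random bipartite matching. In \emph{WINE}, 2021.

\bibitem[Chawla et~al.(2010a)]{CHMS}
S.~Chawla, J.~D. Hartline, D.~L. Malec, and B.~Sivan. Multi-parameter mechanism design and sequential posted pricing. In \emph{STOC}, 2010.

\bibitem[Chawla et~al.(2010b)]{CMS}
S.~Chawla, D.~L. Malec, and B.~Sivan. The power of randomness in Bayesian optimal mechanism design. In \emph{EC}, 2010.

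\bibitem[Chawla and Miller(2016)]{CM16}
S.~Chawla and J.~B. Miller. Mechanism design for subadditive agents via an ex ante relaxation. In \emph{EC}, 2016.

\bibitem[Chawla et~al.(2019)]{CTT19}
S.~Chawla, Y.~Teng, and C.~Tzamos. Buy-many mechanisms are not much better than item pricing. In \emph{EC}, 2019.

\bibitem[Chawla et~al.(2023)]{CRTT}
S.~Chawla, R.~Rezvan, Y.~Teng, and C.~Tzamos. Buy-many mechanisms for many unit-demand buyers. In \emph{WINE}, 2023.

\bibitem[Dughmi et~al.(2024)]{DKP}
S.~Dughmi, Y.~H. Kalayci, and N.~Patel. Limitations of stochastic selection problems with pairwise independent priors. In \emph{STOC}, 2024.

\bibitem[Gravin and Wang(2024)]{GW24}
N.~Gravin and Z.~Wang. On robustness to $k$-wise independence of optimal Bayesian mechanisms. In \emph{FOCS}, 2024.

\bibitem[Hart and Nisan(2012)]{HN12}
S.~Hart and N.~Nisan. Approximate revenue maximization with multiple items. In \emph{EC}, 2012.

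\bibitem[Hart and Nisan(2013)]{HN13}
S.~Hart and N.~Nisan. The menu-size complexity of auctions. In \emph{EC}, 2013.

\bibitem[Huang(2026)]{H26}
Y.~Huang. A Bulow--Klemperer theorem for bundling and improved approximation bounds for simple auctions. arXiv:2610.24973, 2026.

\bibitem[Joffe(1974)]{J74}
A.~Joffe. On a set of almost deterministic $k$-independent random variables. \emph{Annals of Probability}, 2(1), 1974.

\bibitem[Kleinberg and Weinberg(2012)]{KW12}
R.~Kleinberg and S.~M. Weinberg. Matroid prophet inequalities. In \emph{STOC}, 2012.

\bibitem[Li and Yao(2013)]{LY13}
X.~Li and A.~C.-C. Yao. On revenue maximization for selling multiple independently distributed items. \emph{PNAS}, 110(28), 2013.

\bibitem[Livanos et~al.(2024)]{LPS24}
V.~Livanos, K.~Patton, and S.~Singla. Improved mechanisms and prophet inequalities for graphical dependencies. In \emph{EC}, 2024. arXiv:2406.05077.

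\bibitem[Ma and Simchi-Levi(2021)]{MS21}
W.~Ma and D.~Simchi-Levi. Reaping the benefits of bundling under high production costs. In \emph{AISTATS}, 2021.

\bibitem[Myerson(1981)]{M81}
R.~Myerson. Optimal auction design. \emph{Mathematics of Operations Research}, 6(1), 1981.

\bibitem[Ronen(2001)]{R01}
A.~Ronen. On approximating optimal auctions. In \emph{EC}, 2001.

\bibitem[Rubinstein and Weinberg(2015)]{RW15}
A.~Rubinstein and S.~M. Weinberg. Simple mechanisms for a subadditive buyer and applications to revenue monotonicity. In \emph{EC}, 2015.

\bibitem[Yao(2015)]{Y15}
A.~C.-C. Yao. An $n$-to-$1$ bidder reduction for multi-item auctions and its applications. In \emph{SODA}, 2015.

\end{thebibliography}
\end{document}
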